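\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\sm}{\setminus}
\newcommand{\K}{{\mathcal K}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\st}[1]{\langle #1\rangle}

\title[Combinatorial formulas for all finite-type classes]{Combinatorial formulas for all finite-type cohomology classes of spaces of long knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite-type cohomology class of the space of long knots in $\R^n$, $n\ge3$, of any degree and with any coefficients, has a combinatorial formula. For a class of order $p$ the formula counts configurations of at most $2p$ points of the knot, subject to at most $(n-1)p$ linear equations and some linear inequalities. No derivatives occur, and the formulas are produced by a finite algorithm.

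For the Teiblum--Turchin class we give a three-term arrow formula over $\Z$, valid for all $n\ge 3$. As a corollary of the method, we prove the Budney--Conant--Scannell--Sinha conjecture that embedding calculus gives universal additive finite-type knot invariants over $\Z$.
\end{abstract}

\maketitle

\section{Introduction}

Finite-type cohomology classes of knot spaces \cite{V90} are defined by duality with cycles in a resolution of the discriminant. This definition does not say how to evaluate a class on a given family of knots. For invariants of knots in $\R^3$ this is done by the Gauss diagram formulas of Polyak and Viro \cite{PV}, which exist for all finite-type invariants by the theorem of Goussarov, Polyak and Viro \cite{GPV}.

Vassiliev \cite{V01} extended the notion of a combinatorial formula to classes of positive degree. His main theorem is a formula for the Teiblum--Turchin class reduced mod $2$; it involves conditions on both points and tangent vectors. He asked \cite[\S3.6]{V01} for a version over $\Z$, and for an algorithm that works for all finite-type classes.

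Later explicit formulas mostly concern degree $1$ and $n=3$. Sakai \cite{Sa} constructed a real $1$-cocycle by configuration space integrals. Mortier \cite{M1,M2} found an integral combinatorial cocycle $\alpha_3^1$ which agrees with the Teiblum--Turchin class mod $2$. Zhang \cite{Zh} found three more combinatorial cocycles, conjecturally of order $4$. Classes of orders $4$ and $5$ were detected through their principal parts in \cite{M3}, using Moriya's comparison of the Vassiliev and Sinha spectral sequences over a field \cite{Mo}. As far as we know, no existence theorem for combinatorial formulas covering all classes of positive degree was available.

We begin with two conventions.

{\bf 1. Long knots.} Let $n\ge3$. Denote by $\K$ the space of smooth maps $f:\R\to\R^n$ equal to $te_1$ outside a compact set, with the direct limit topology, and by $\U\subset\K$ the space of embeddings. The coefficient group $G$ is any abelian group. We put $\eta=(-1)^{n-1}$.

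{\bf 2. Formulas.} A formula of degree $d$ assigns an element of $G$ to each generic oriented smooth $d$-simplex in $\U$. It {\em represents} $\alpha\in H^d(\U;G)$ if, for every generic piecewise smooth map $\varphi:Z\to\U$ of a finite simplicial complex, the resulting cochain on $Z$ is a cocycle in the class $\varphi^*\alpha$. In particular it computes $\alpha$ on generic cycles.

\subsection{Results for the Teiblum--Turchin class}

\begin{proposition}[{\cite[Proposition 1 and Corollary 1]{V01}}]\label{known}
In $H^{3n-8}(\U;\Z)$ the only class of order $\le2$ is zero, and the classes of order $\le3$ form an infinite cyclic group.
\end{proposition}

The {\em Teiblum--Turchin class} $TT$ is a generator of this group. Let ${\bf p}:\R^n\to\R^{n-1}$ be the projection along $e_n$. For points $t_1<\dots<t_5$, write $i\to j$ if $f(t_i)-f(t_j)$ is a positive multiple of $e_n$. In a generic $(3n-8)$-dimensional family, three such conditions define finitely many pairs $(t,f)$. We give each pair the sign of the Jacobian of the three vectors ${\bf p}(f(t_i)-f(t_j))$, taken in the order listed, with respect to $t_1,\dots,t_5$ and the parameters of the family.

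\begin{theorem}\label{tt}
For every $n\ge3$, the integral class $\pm TT$ is represented by
$$N_a-N_b+(-1)^{n-1}N_c,$$
where $N_a,N_b,N_c$ are the algebraic numbers of pairs $(t,f)$ such that, respectively,

a) $4\to1$, \ $2\to5$, \ $5\to3$;

b) $1\to3$, \ $4\to2$, \ $2\to5$;

c) $3\to1$, \ $5\to2$, \ $2\to4$.
\end{theorem}

For $n=3$ this formula, like Mortier's $\alpha_3^1$, consists of three diagrams with a triple crossing, and we claim no novelty for that shape. The new points are its validity in all dimensions and its identification with $TT$ over $\Z$.

\subsection{Answers for arbitrary classes}

Fix linear functions $\ell_0,\ell_1,\dots$ on $\R^n$ with $\ell_j(e_1)>0$, in general position (see \S\ref{nerve}).

\begin{definition}
An {\em order diagram} with $k$ points and $m$ equations is a sequence $D=(\pi_0,\dots,\pi_m)$ of orderings of $\{1,\dots,k\}$, where $\pi_m$ is strict and each $\pi_j$ with $j<m$ has exactly one tied pair $a_j<b_j$. A {\em representation} of $D$ in a knot $f$ is a collection $s_1<\dots<s_k$ such that, for every $j$, the numbers $\ell_j(f(s_1)),\dots,\ell_j(f(s_k))$ are ordered according to $\pi_j$.
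\end{definition}

If $m=d+k$, a generic $d$-simplex of knots contains finitely many representations of $D$. We count them with the sign of the Jacobian of the $m$ functions $\ell_j(f(s_{b_j})-f(s_{a_j}))$ with respect to $s_1,\dots,s_k$ and the parameters. So a $G$-linear combination of such diagrams is a formula of degree $d$.

\begin{theorem}\label{main}
Let $n\ge3$, $p\ge1$, $d\ge0$, and put
$$q=\min\big(2p,\ (n-1)p-d\big).$$

A. Every class of order $\le p$ in $H^d(\U;G)$ is represented by a $G$-linear combination of order diagrams with at most $q$ points. In particular, each of them has at most $(n-1)p$ equations.

B. There is an explicit finite chain complex, computable by linear programming, such that rule \eqref{coef} below turns each of its $G$-valued $d$-cocycles into such a formula. The classes represented by these formulas are exactly the classes of order $\le p$.
\end{theorem}

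An arrow of a Gauss diagram imposes $n-1$ equations, so the bounds correspond to the $p$ arrows in \cite{GPV}. Unlike the formulas of \cite{GPV} and of Theorem \ref{tt}, those of Theorem \ref{main} use several projections.

Now let $n=3$, and let $ev_N:\U\to T_N$ be the map to the $N$th stage of the Goodwillie--Weiss tower. Budney, Conant, Scannell and Sinha \cite{BCSS} conjectured that $\pi_0ev_N$ is a universal additive invariant of order $\le N-1$ over $\Z$. It is an additive invariant of this order \cite{BCKS}, and it is surjective \cite{Ko}. The conjecture was known over $\mathbb Q$, over the $l$-adic integers for $N\le l+2$, and over $\Z$ for $N\le7$; see \cite{BH,Ko}. That real finite-type invariants factor through the tower is due to Voli\'c \cite{Vo}.

\begin{corollary}\label{bcss}
For every $N\ge1$, two long knots in $\R^3$ have the same image in $\pi_0T_N$ if and only if no invariant of order $\le N-1$, with values in any abelian group, distinguishes them. Hence the conjecture of \cite{BCSS} holds.
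\end{corollary}

\section{Methodology: resolutions and local classes}\label{method}

We compare Vassiliev's resolution with a version of Sinha's cosimplicial model \cite{S1,S2}, passing through Goodwillie's punctured knots (see \cite{S2}). We use no convergence theorem, so the case $n=3$ is included. Singular chains are normalized throughout.

\subsection{The resolution}

Let $\bar\R=[-\infty,\infty]$. For $f\in\K$, the divided difference
$$f[a,b]=\frac{f(b)-f(a)}{b-a},\qquad f[a,a]=f'(a),$$
extends smoothly to $\bar\R^2$, and equals $e_1$ when $a$ or $b$ is infinite. A {\em chord} is a pair $a\le b$ in $\bar\R$. The map $f$ is a knot if and only if $f[a,b]\ne0$ for all chords.

For a finite set $I$ of chords with finite endpoints, let $L(I)\subset\K$ be given by the equations $f[a,b]=0$, $(a,b)\in I$. Its codimension is $nr$, where $r\le|I|$ is the {\em complexity} of $I$. Such a set has at most $2r$ endpoints and at most $r(r+1)/2$ elements.

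Embed the triangle of chords in $\R^T\subset S^T$, with $T$ so large that all the sets of chords considered below, and their pairwise unions, are affinely independent. The $p$th term of the resolution \cite[\S2.2]{V01} is the closed set $F_p\subset\K\times S^T$ of pairs $(f,x)$ such that $x$ is an interior point of the simplex spanned by a set $I(x)$ of complexity $\le p$, and $f\in L(I(x))$. If $(f_i,x_i)\to(f,x)$ in $F_p$, then each chord of $I(x)$ is a limit of chords of the $I(x_i)$.

Put $\Omega=(\K\times S^T)\sm F_p$. This set contains $\U\times S^T$.

\begin{definition}\label{order}
A class in $H^d(\U;G)$ has {\em order $\le p$} if it is the pullback of a class in $H^{T+d}(\Omega;G)$ by the chain map $z\mapsto z\times[S^T]$.
\end{definition}

This is Definition 1 of \cite{V01} in Alexander dual form. Indeed, let $P\subset\K$ be an approximating affine subspace of dimension $\omega$. Duality maps $H^{T+d}(\Omega\cap(P\times S^T))$ onto the Borel--Moore group $\bar H_{\omega-d-1}(F_p\cap(P\times S^T))$. The kernel consists of the constants for $d=0$ and is zero otherwise. The pullback above becomes the linking number with the projection of the cycle to $P$, and the stabilization maps become restrictions. Finally, the homology of an open subset of $\K\times S^T$ is the direct limit over the subspaces $P$, so a compatible system of classes comes from a class on $\Omega$.

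\subsection{Local classes}

Let $\Delta^k=\{-\infty\le t_1\le\dots\le t_k\le\infty\}$, with $t_0=-\infty$ and $t_{k+1}=\infty$. The coface $d^i:\Delta^{k-1}\to\Delta^k$, $0\le i\le k$, has image $t_i=t_{i+1}$. We orient the simplices so that $\partial\Delta^k=\sum(-1)^id^i\Delta^{k-1}$. Put
$$Y^k=\{(t,f)\in\Delta^k\times\K:\ f[t_a,t_b]\ne0\ \text{ for } 1\le a\le b\le k\}.$$
The cofaces act on these spaces. For any system $X^\bullet$ of spaces with cofaces, define a chain complex $\Tot_qX$ by
\begin{equation}\label{tot}
(\Tot_qX)_i=\bigoplus_{k=0}^qC_{i+k}(X^k),\quad (Dz)_k=(-1)^k\Big(\partial z_k-\sum_r(-1)^rd^rz_{k-1}\Big).
\end{equation}
Let $\HH^d_q=H^d(\Tot_qY;G)$; this is zero for $q<0$. The chain map $z\mapsto(\Delta^k\times z)_k$ induces $\HH^d_q\to H^d(\U;G)$. Classes in its image are called {\em $q$-local}.

Let $M_k$ be the space of collections $(z_1,\dots,z_k,v_1,\dots,v_k)$ of distinct points $z_a$ and nonzero vectors $v_a$ in $\R^n$. Since $Y^k$ is open in $\Delta^k\times\K$, removing its part over $\partial\Delta^k$ does not change its weak homotopy type. Over the interior, taking values and derivatives at the $t_a$ is a surjective affine map $\K\to(\R^n)^{2k}$, with a right inverse continuous in $t$. Hence the fibre of $Y^k$ over an interior point is weakly equivalent both to $Y^k$ and to $M_k$.

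The group $H^*(M_k;\Z)$ is free and is concentrated in degrees divisible by $n-1$ \cite{Co}. Therefore the exact sequence
\begin{equation}\label{red}
\HH^d_{q-1}\to\HH^d_q\to H^{d+q}(M_q;G)
\end{equation}
shows that a $q$-local class is $(q-1)$-local unless $n-1$ divides $d+q$.

\subsection{Classes of finite order are local}

\begin{proposition}\label{local}
Every class $\alpha\in H^d(\U;G)$ of order $\le p$ is $q$-local for $q=\min(2p,(n-1)p-d)$.
\end{proposition}

\begin{proof}
{\em Step 1: making holes.} Choose bounded open intervals $J_0<\dots<J_{2p}$ in $\R$ with disjoint closures. For a nonempty set $S\subset\{0,\dots,2p\}$ put $J_S=\bigcup_{i\in S}J_i$ and
$$E_S=\{f\in\K:\ f[a,b]\ne0\ \text{ whenever } a,b\notin J_S\}.$$
Let $F_p(S)\subset F_p$ be the closed subset where no chord of $I(x)$ has an endpoint in $J_S$. Let $\Omega_S$ be its complement in $\K\times S^T$. Then
$$E_S\times S^T\subset\Omega_S,\qquad \Omega_S=\bigcup_{i\in S}\Omega_{\{i\}},\qquad \Omega=\bigcap_{i=0}^{2p}\Omega_{\{i\}}.$$
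The last equality holds because $I(x)$ has at most $2p$ endpoints, so it misses one of the $2p+1$ holes.

For a diagram of spaces $X_S$, define $\Tot^\square X=\bigoplus_SC_{*+|S|-1}(X_S)$ as in \eqref{tot}. Here $d^r$ is the map $X_{S\sm\{i_r\}}\to X_S$ for $S=\{i_0<\dots<i_k\}$.

The diagonal map $C_*(\Omega)\to\Tot^\square\Omega_\bullet$ into the terms with $|S|=1$ is a quasi-isomorphism. To see this, replace $C_*(\Omega_S)$ by the quasi-isomorphic subcomplex $\sum_{i\in S}C_*(\Omega_{\{i\}})$. A singular simplex then occurs for exactly those $S$ which meet the set of $i$ such that it lies in $\Omega_{\{i\}}$. With the differential $\sum(-1)^rd^r$, these $S$ span the cochain complex of a $2p$-simplex relative to a face. This complex is acyclic unless the face is empty, that is, unless the singular simplex lies in $\Omega$. In that case its cohomology is $\Z$, in degree $0$.

So the class on $\Omega$ defining $\alpha$ extends to a cocycle $(u_S)$ on $\Tot^\square\Omega_\bullet$, with $\deg u_S=T+d+|S|-1$. Taking products with $[S^T]$, we obtain a cocycle on $\Tot^\square E_\bullet$ which restricts to $\alpha$.

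{\em Step 2: a vanishing line.} We claim that $H_i(\Omega_S;\Z)=0$ for $i>T+(n-1)p$. It suffices to prove this after intersecting with $P\times S^T$, for an affine subspace $P$ of finite dimension $\omega$.

Stratify $F=F_p(S)\cap(P\times S^T)$ by $m=|I(x)|$. Each stratum maps continuously to the space of $m$-element sets of chords. A nonempty fibre is the product of an open $(m-1)$-simplex and an affine space of dimension at least $\omega-n\min(m,p)$. Hence the compactly supported cohomology of each fibre vanishes in degrees below $\omega-1-(n-1)p$. By the Leray spectral sequence the same holds for each stratum, and so for $F$. By Poincar\'e duality, the homology group in question lies in an exact sequence between $H_c^{\omega+T-i-1}(F)$ and $H_c^{\omega+T-i}(P\times S^T)$. Both vanish, which proves the claim.

Thus $H^i(\Omega_S;G)=0$ for $i\ge T+(n-1)p+2$. Subtracting coboundaries, starting from the largest sets $S$, we can make $u_S=0$ whenever
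$$|S|-1>q':=\min(2p,(n-1)p+1-d).$$
From now on all total complexes are truncated to $|S|-1\le q'$.

{\em Step 3: replacing intervals by points.} For $S=\{i_0<\dots<i_k\}$ and $t\in\Delta^k$ put
$$S(t)=\{i_r\in S:\ t_r<\inf J_{i_r},\ \ \sup J_{i_r}<t_{r+1}\}.$$
This set is nonempty: take the least $r$ with $t_{r+1}>\sup J_{i_r}$. No $t_a$ lies in $J_{S(t)}$. Therefore the space
$$X_S=\{(t,f)\in\Delta^k\times\K:\ f\in E_{S(t)}\}$$
satisfies $\Delta^k\times\U\subset X_S\subset Y^k$, and it projects to $E_S$. We have $S(d^rt)=(S\sm\{i_r\})(t)$. So the cofaces make $X_\bullet$ into a diagram, and all these maps are maps of diagrams.

The inclusion $X_S\subset Y^k$ is a weak equivalence. Indeed, choose $t^*$ with $S(t^*)=S$. Moving $t$ linearly to $t^*$, in a coordinate $\bar\R\cong[0,1]$, can only enlarge $S(t)$. So $X_S$ retracts onto $\{t^*\}\times E_S$. Next, the set $\R\sm J_S$ consists of two rays and $k$ closed intervals. Shrink the intervals towards the points $t_a^*$ and move the ends of the rays towards infinity. This enlarges $E_S$ by weak equivalences, as one sees by composing $f$ with a compactly supported isotopy of $\R$ performing the shrinking. Every compact subset of the fibre of $Y^k$ over $t^*$ lies in one of the enlarged spaces. This proves the assertion.

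Pull our cocycle back from $\Tot^\square E_\bullet$ to $\Tot^\square X_\bullet$. Its further pullback by $z\mapsto(\Delta^{|S|-1}\times z)_S$ is $\alpha$, since the terms with $|S|>1$ project to degenerate chains in $E_S$. Up to a coboundary, it extends to the total complex of the diagram $S\mapsto Y^{|S|-1}$. Now pull it back to $\Tot_{q'}Y$ by the chain map $(z_k)_k\mapsto(z_{|S|-1})_S$. This shows that $\alpha$ is $q'$-local.

If $q'>q$, then $q'=q+1$ and $d+q'=(n-1)p+1$. This is not divisible by $n-1$, so \eqref{red} completes the proof.
\end{proof}

\subsection{Local classes have finite order}

\begin{proposition}\label{converse}
If $d+q<(n-1)(p+1)$, then every $q$-local class of degree $d$ has order $\le p$.
\end{proposition}

\begin{proof}
By \eqref{red} we may assume $d+q\le(n-1)p$. Remove from $\Delta^k\times\K\times S^T$ the closed set of triples $(t,f,x)$ such that $(f,x)\in F_p$ and all endpoints of $I(x)$ are among the $t_a$. Call the complement $\Omega^k$. The cofaces act on these spaces, and $\Omega^k$ contains both $Y^k\times S^T$ and $\Delta^k\times\Omega$. We claim that
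\begin{equation}\label{iso}
\times[S^T]:H_i(Y^k)\to H_{i+T}(\Omega^k)\ \text{ is bijective for } 0\le i<(n-1)(p+1).
\end{equation}

As for $Y^k$, we may pass to the fibre over an interior point of $\Delta^k$. Here we also use that the $k(k+1)/2$ chords of $t$ can be brought to a fixed position by affine automorphisms of $\R^T$ depending continuously on $t$. We may then replace $\K$ by $V=(\R^n)^{2k}$; put $\omega=\dim V$. Now $Y^k$ becomes $V\sm\Lambda$, where $\Lambda$ is the arrangement of the subspaces $z_a=z_b$ and $v_a=0$. The space $\Omega^k$ becomes $(V\times S^T)\sm R_p$, where $R_p$ is the part of complexity $\le p$ of the simplicial resolution $R$ of $\Lambda$.

The projection $R\to\Lambda$ is proper with convex fibres, so $H_c^*(\Lambda)\cong H_c^*(R)$. The space $R_r\sm R_{r-1}$ is a disjoint union of products of $\R^{\omega-nr}$ and a simplex with some faces removed. The second factor has $H_c^*$ only in degree $r-1$; this is the computation of the homology of complexes of connected graphs \cite{V93}. Hence $H^j_c(\Lambda)\to H^j_c(R_p)$ is bijective for $j>\omega-1-(n-1)(p+1)$. Also $H_c^j(V)\to H_c^j(V\times S^T)$ is bijective for $j\le\omega$. The five lemma and Poincar\'e duality, with $j=\omega-i$, give \eqref{iso}.

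Let $Q_k$ be the mapping cone of $C_*(Y^k)\to C_{*+T}(\Omega^k)$. By \eqref{iso} and the inequality $d+k+1<(n-1)(p+1)$, we have $H^{d+k+1}(Q_k;G)=0$ for all $k\le q$. So every class in $\HH^d_q$ comes from $H^{T+d}(\Tot_q\Omega^\bullet;G)$. Pulling the latter class back by $z\mapsto(\Delta^k\times z)_k$, $z\in C_*(\Omega)$, gives the class required by Definition \ref{order}.
\end{proof}

In particular, the number $(n-1)p$ in Proposition \ref{local} cannot be lowered for any class of order exactly $p$.

\section{Proof of Theorem \ref{tt}}

In this section $G=\Z$ and $d=3n-8$, so that $d+5=3(n-1)$.

\subsection{The cocycle}

For $i\ne j$ put $u_{ij}=\operatorname{sign}(i-j)f[t_i,t_j]$. Let $a_{ij}\subset Y^k$ be the closed set where $u_{ij}$ is a positive multiple of $e_n$, cooriented by ${\bf p}(u_{ij})$. We write intersections as products, and put
$$w=a_{41}a_{25}a_{53}-a_{13}a_{42}a_{25}+\eta\,a_{31}a_{52}a_{24}.$$

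We first check that the equations of each term are independent as equations on $f$, at every point of that term in $Y^5$. All the $t_a$ are finite at such a point. A dependence would require two of the three chords to coincide, or the three to form a triangle.

In the first term, $f[t_1,t_4]$ and $f[t_3,t_5]$ point up and $f[t_2,t_5]$ points down. If the first two chords coincide, then so does the third, which is impossible. A triangle requires $(t_1,t_4)=(t_2,t_3)$, and then $3\to2\to5\to3$, which is also impossible. In the other two terms, the only chords of the same direction are $(t_1,t_3)$ and $(t_2,t_5)$. If they coincide, then so does $(t_2,t_4)$, which has the opposite direction. A triangle would require $t_2<t_4=t_1$.

Thus the terms are closed cooriented submanifolds of codimension $3(n-1)$. Consider the smooth simplices in the $Y^k$, $k\le5$, all of whose faces are transverse to these submanifolds after any sequence of cofaces leading to $Y^5$. Perturbing $f$ shows that these simplices compute the homology of $Y^k$. On them, intersection with $w$ is a cocycle.

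\begin{lemma}\label{closed}
$\sum_{i=0}^5(-1)^i(d^i)^*w=0$.
\end{lemma}

\begin{proof}
The terms $i=0,5$ are empty. Transverse intersection numbers do not change under small perturbations, so it suffices to work in the part of $Y^4$ where the four points are distinct and finite. There the following identities of cooriented submanifolds hold:
\begin{gather*}
a_{ij}a_{kl}=\eta\,a_{kl}a_{ij},\qquad a_{ij}a_{ji}=0,\\
a_{ij}a_{ik}=a_{ij}a_{jk}+\eta\,a_{ik}a_{kj},\qquad a_{ik}a_{jk}=a_{ij}a_{jk}+\eta\,a_{ji}a_{ik}.
\end{gather*}
The last two are obtained by distinguishing which of two points on a vertical line is higher. Write $\st{ijkl}=a_{ij}a_{jk}a_{kl}$. The pullbacks of the three terms are as follows.
$$
\begin{array}{c|ccc}
 & a_{41}a_{25}a_{53} & a_{13}a_{42}a_{25} & a_{31}a_{52}a_{24}\\ \hline
d^1 & \st{3142} & \st{3142}+\eta\st{3124} & \st{2413}+\eta\st{4213}\\
d^2 & 0 & \st{1324}+\eta\st{3124} & \st{4231}+\eta\st{4213}\\
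d^3 & \st{2431} & \st{1324} & \st{4231}\\
d^4 & \st{2431}+\eta\st{2413} & 0 & 0
\end{array}
$$
The alternating sums of the columns are $-\st{3142}+\eta\st{2413}$, \ $-\st{3142}$ and $-\st{2413}$. With coefficients $1,-1,\eta$ they add up to zero.
\end{proof}

So $w$, with zero components for $k<5$, defines an element of $\HH^d_5$. Its image $W\in H^d(\U;\Z)$ is represented, up to a global sign, by the formula of Theorem \ref{tt}. By Proposition \ref{converse}, $W$ has order $\le3$.

\subsection{Principal part of the cocycle}

By \cite{Co}, the graded commutative ring $H^*(Y^k)$ has generators $x_{ab}$, $1\le a\le b\le k$, of degree $n-1$, with relations
$$x_{ab}^2=0,\qquad x_{ab}x_{bc}=x_{ab}x_{ac}+x_{ac}x_{bc}\quad(a<b<c).$$
Here $x_{ab}$ is pulled back from $\R^n\sm0$ by $f[t_a,t_b]$. It is normalized so that $[a_{ij}]=x_{ij}$ and $[a_{ji}]=-\eta x_{ij}$ for $i<j$. An inner coface identifies two neighbouring indices. An outer coface kills the generators containing the first, respectively the last, index.

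Let $\A^k=H^{3(n-1)}(Y^k)$, with differential $\delta=\sum(-1)^i(d^i)^*$. Put
\begin{align*}
m_1&=x_{13}x_{24}x_{25},& m_2&=x_{14}x_{25}x_{35},& m_3&=x_{25}x_{13}x_{14},\\
m_4&=x_{35}x_{14}x_{24},& m_5&=x_{24}x_{13}x_{15},& m_6&=x_{24}x_{15}x_{35}.
\end{align*}
Then $[w]=m_2+(1+\eta)m_1$. The complex $\A^\bullet$ and its reduction to diagrams without short chords were studied by Turchin \cite{Tu}. We give the computation we need, in our signs.

\begin{lemma}\label{gen}
The homology of $(\A^\bullet,\delta)$ at $\A^5$ is generated by $[w]$.
\end{lemma}

\begin{proof}
Inserting unused indices makes $\A^\bullet$ a simplicial abelian group. So we may factor out the acyclic subcomplex spanned by the monomials that miss an index. Call $x_{aa}$ a {\em loop} and $x_{a,a+1}$ {\em short}. A remaining monomial in $\A^5$ is either a loop times two disjoint chords, or a chord times a two-edge tree on the other three indices. Let $z$ be a cycle.

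A monomial of the first kind is obtained by contracting a short chord of a unique diagram $C$ of three disjoint chords on six points. Let $c_i$ be the coefficient of $(-1)^i(d^i)^*C$ in $z$, where $(i,i+1)$ is a chord of $C$. If $(j,j+1)$ is another chord of $C$, then the monomial obtained by contracting both has coefficient $\pm(c_i-c_j)$ in $\delta z$. So all the $c_i$ are equal. Subtracting a multiple of $\delta C$ for each $C$, we may assume that $z$ has no loops.

For trees on $a<b<c$ use the basis $x_{ab}x_{ac}$, $x_{ac}x_{bc}$. Each short chord of a basis monomial contributes a monomial with a loop to $\delta z$, and these contributions are linearly independent. Hence $z$ involves only basis monomials without short chords. These are $m_1,\dots,m_6$. The relations give
\begin{align*}
\delta(x_{16}x_{24}x_{35})&=-\eta(m_5+m_6),\\
\delta(x_{13}x_{25}x_{46})&=m_1+m_4-\eta(m_5+m_6),\\
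\delta(x_{14}x_{25}x_{36})&=m_1-m_2-m_3+m_4-\eta(m_5+m_6),\\
\delta(x_{14}x_{26}x_{35})&=\eta m_1-m_2-\eta m_3-m_5 .
\end{align*}
So $z$ is homologous to a combination of $m_1$ and $m_2$. Finally, $\delta m_1=\eta\tau$ and $\delta m_2=-(1+\eta)\tau$, where $\tau=x_{13}x_{14}x_{24}$ has infinite order. Such a combination is therefore a cycle only if it is a multiple of $m_2+(1+\eta)m_1$.
\end{proof}

\subsection{End of the proof}

By Proposition \ref{local}, $TT$ comes from a cocycle on $\Tot_5Y$. The class of its last component is a cycle in $\A^5$. By Lemma \ref{gen} it equals $c[w]+\delta y$, with $c\in\Z$ and $y\in\A^6$.

Regard a cocycle representing $y$ as a cochain on $\Tot_6Y$. Its coboundary is a cocycle on $\Tot_5Y$ whose last component represents $\pm\delta y$, and whose image in $H^d(\U)$ is zero. Hence $TT-cW$ is $4$-local, by \eqref{red}. Since $d+4<3(n-1)$, it has order $\le2$ by Proposition \ref{converse}. By Proposition \ref{known} it is zero. As $W$ lies in the infinite cyclic group generated by $TT$, we get $c=\pm1$. \qed

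\section{Proofs of Theorem \ref{main} and Corollary \ref{bcss}}

By Propositions \ref{local} and \ref{converse}, the classes of order $\le p$ are exactly the $q$-local ones. It remains to compute $\HH^d_q$ by a finite complex and to turn its cocycles into formulas. Below, $k\le q$.

\subsection{General position and the finite complex}\label{nerve}

For $y\in M_k$ put $y_{ab}=z_b-z_a$ for $a<b$, and $y_{aa}=v_a$. We use the functions $\ell_0,\dots,\ell_\nu$, where $\nu=(n-1)p(2p+1)$. {\em General position} means the following.

(i) Any $n$ of the $\ell_j$ are linearly independent.

(ii) Consider a system of equations $\ell_j(y_{ab})=0$ in which the indices $j$ are distinct, except that one $j$ may occur with two different pairs $(a,b)$. Then the system is linearly independent or has no solution in $M_k$.

These conditions hold outside a proper algebraic subset, so the $\ell_j$ can be taken rational. To see this for (ii), fix $y$. The equations are independent as equations on the $\ell_j$, unless the two vectors with the same $j$ are parallel. In that case one equation is lost, but $y$ satisfies a condition of codimension $n-1$. So the semialgebraic set of solutions $(\ell,y)$ has codimension at least the number of equations. The same is then true of its fibre over a generic $\ell$, which is open in a linear subspace.

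We call $\varphi:Z\to\U$ {\em generic} if the following holds for every open simplex $\sigma$ of $Z$ and every system as in (ii): the equations $\ell_j(f[s_a,s_b])=0$ are transverse on $\{s_1<\dots<s_k\}\times\sigma$. Values and derivatives of $f$ at distinct points can be varied independently. So by (ii) and the transversality theorem, generic maps are dense.

A {\em state} is a collection of signs $\varepsilon=(\varepsilon_{ab})_{a\le b}$. The sets
$$\{y\in M_k:\ \varepsilon_{ab}\,\ell_j(y_{ab})>0\ \text{ for all } a\le b\},\qquad 0\le j\le\nu,$$
are open and convex. They cover $M_k$, since by (i) a nonzero vector is annihilated by at most $n-1$ of the $\ell_j$. Let $N^k$ be the nerve of this cover. Its vertices are pairs $(j,\varepsilon)$, and we order the vertices of each simplex by $j$. Whether given vertices span a simplex is a question about the solvability of strict linear inequalities.

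Call an array $u=(u_{ab})_{a\le b}$ of nonzero vectors {\em admissible} if its directions are limits of the directions of the $y_{ab}$, $y\in M_k$. For example, the array $(f[t_a,t_b])$ is admissible for $(t,f)\in Y^k$. The inner cofaces act on arrays by repeating an index. The outer ones add a first or last index, all of whose vectors are $e_1$. These operations preserve admissibility. They induce simplicial cofaces on $N^\bullet$.

Fix $0<\rho\le\min_j\ell_j(e_1)$. For an admissible array put
$$r_j=\min_{a\le b}|\ell_j(u_{ab})|,\qquad \mu_j=\min(1,r_j/\rho),\qquad \lambda_j=\mu_j\prod_{i<j}(1-\mu_i),$$
with $\mu_j=1$ if $k=0$. By (i), some $\lambda_j$ is positive. If $r_j>0$, let $\varepsilon_j$ be the state formed by the signs of the $\ell_j(u_{ab})$. The vertices $(j,\varepsilon_j)$ span a simplex of $N^k$. Let $\psi(u)$ be its point with barycentric coordinates proportional to the $\lambda_j$.

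The map $\psi$ is continuous and commutes with the cofaces, and changing $\rho$ changes it by a homotopy with the same property. By the nerve theorem it gives weak equivalences $Y^k\to|N^k|$. Thus
$$\HH^d_q\cong H^d(\Tot_qN;G),$$
where we now use simplicial chains. This is the finite complex of Theorem \ref{main}B. A $d$-cocycle $w=(w_k)$ on it gives a class $\alpha_w\in H^d(\U;G)$, by means of the maps
\begin{equation}\label{ev}
\Delta^k\times\U\to|N^k|,\qquad (t,f)\mapsto\psi\big((f[t_a,t_b])\big).
\end{equation}

\subsection{Removing the derivatives}

We deform \eqref{ev} so that tangent vectors are replaced by secants. The idea comes from the standard null-homotopy of the Gauss map of long knots (cf.\ \cite{S1}).

Identify $\bar\R$ with $[0,1]$. Let $\beta_0,\dots,\beta_k$ be the barycentric coordinates of a point of $\Delta^k$. Let $\lambda>0$ be the unique number with $\sum_i(\lambda\beta_i-1)_+=1$, and put
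$$g_i=(\lambda\beta_i-1)_+,\qquad\theta_i=(1-\lambda\beta_i)_+,\qquad t_a=g_0+\dots+g_{a-1}.$$
Thus $\theta_i>0$ only if $t_i=t_{i+1}$. In other words, we view $\Delta^k$ as a smaller simplex with a collar attached. For $h\in[0,1]$ and $f\in\U$ define
$$u^h_{ab}=f\big[t_a,\ t_b+(1-t_b)\min(h,\theta_a,\dots,\theta_{b-1})\big].$$
If $t_a<t_b$, this is $f[t_a,t_b]$.

The array $u^h$ is admissible. Indeed, replace each group of points coinciding at a finite $t$ by a cluster near $f(t)$ with consecutive differences $\epsilon^{n_i}u^h_{i,i+1}$. Choose the exponents $n_i>0$ as a strictly increasing function of $\min(h,\theta_i)$. Place the points with infinite $t$ far away on the $e_1$-axis, take $v_a=u^h_{aa}$, and let $\epsilon\to0$.

On the face $\beta_i=0$ we have $g_i=0$ and $\theta_i=1$. It follows that $u^h$ commutes with the cofaces. For $h=0$ we get the array in \eqref{ev}, composed with the map $\beta\mapsto t$. This map is linearly homotopic to the identity, compatibly with the cofaces. So $\alpha_w$ can be computed from the maps $\Psi_k=\psi(u^1)$.

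For $I\subset\{1,\dots,k-1\}$, consider the part of the interior of $\Delta^k$ where $\theta_i>0$ for $i\in I$ and $g_i>0$ for all other $i\in\{0,\dots,k\}$. It has $k$ coordinates: the $k-|I|$ distinct values of the $t_a$, and the numbers $t_i+(1-t_i)\theta_i$, $i\in I$. Call a {\em chamber} a component of the set where these $k$ numbers are distinct. Sorting them identifies each chamber $c$ with $\{s_1<\dots<s_k\}$. Let $o(c)=\pm1$ compare the orientation of $\Delta^k$ with that given by $(s_1,\dots,s_k)$. The construction has two properties.

(P1) On a chamber $c$ we have $u^1_{aa}=e_1$. For $a<b$ we have $u^1_{ab}=f[s_{a'},s_{b'}]$, where the pair $a'<b'$ depends only on $a$, $b$ and $c$.

(P2) At any point outside the chambers, there are at most $k-1$ real numbers $s_i$ such that each $u^1_{ab}$ is $e_1$ or a divided difference $f[s_i,s_j]$.

For a strict ordering $\pi$ of $\{1,\dots,k\}$, let $\varepsilon_c(\pi)$ be the following state: $\varepsilon_{aa}=+$, and for $a<b$, $\varepsilon_{ab}=+$ if and only if $b'$ is higher than $a'$ in $\pi$.

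\subsection{The formula}

Let $D=(\pi_0,\dots,\pi_m)$ be an order diagram with $k$ points, where $m=d+k$. For $j<m$, let $\pi_j^+$ and $\pi_j^-$ be obtained by resolving the tie with $b_j$ higher, respectively lower, than $a_j$. Give $D$ the coefficient
\begin{equation}\label{coef}
(-1)^m\sum_c o(c)\sum_{\kappa\in\{\pm1\}^m}\kappa_0\cdots\kappa_{m-1}\;
w_k\big(\varepsilon_c(\pi_0^{\kappa_0}),\dots,\varepsilon_c(\pi_{m-1}^{\kappa_{m-1}}),\varepsilon_c(\pi_m)\big).
\end{equation}
Here the $j$th state stands for the vertex with label $j$, and $w_k$ is zero on sequences that are not simplices. We show that this combination of diagrams represents $\alpha_w$.

Let $\varphi:Z\to\U$ be generic, and give $\Delta^k\times Z$ the product cell structure. By (P1), (P2) and genericity, the functions $r_0,\dots,r_m$ of the array $u^1$ have no common zero on a closed cell of dimension $m\le\nu$. So, for small $\rho$, at each point of this cell some $\mu_j$ with $j\le m$ equals $1$. The cell is then mapped to the subcomplex with labels $\le m$, which has dimension $\le m$. Since also $\dim N^k\le\nu$, all the maps $\Psi_k$ are cellular. They commute with the cofaces, so $\varphi^*\alpha_w$ is the class of the simplicial cocycle
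\begin{equation}\label{cell}
\sigma\mapsto\sum_k w_k\big(\Psi_{k*}[\Delta^k\times\sigma]\big).
\end{equation}

Let $\dim\sigma=d$ and $m=d+k$. By (P2) and genericity, the common zeros of $r_0,\dots,r_{m-1}$ on the closed cell $\Delta^k\times\sigma$ lie in products of chambers with the interior of $\sigma$. They are isolated, hence finite in number. At such a zero, genericity shows that the numbers $\ell_j(f(s_i))$ have exactly one tie for each $j<m$, and no tie for $j=m$. So the zero is a representation of a unique diagram $D$. Near it, the functions $\xi_j=\ell_j(f[s_{a_j},s_{b_j}])$, $j<m$, are local coordinates, and $r_j=|\xi_j|$.

We compute $\Psi_{k*}[\Delta^k\times\sigma]$ by counting preimages of the barycentres of the $m$-simplices with labels $0,\dots,m$. These preimages are given by
$$r_j=\rho/(m+1-j)\quad(j<m),\qquad r_m\ge\rho.$$
For small $\rho$ they all lie near the common zeros. Near each zero there are exactly $2^m$ of them, one for each choice of signs $\kappa_j$ of the $\xi_j$. Such a point maps to the simplex displayed in \eqref{coef}. The matrix $\partial(\lambda_0,\dots,\lambda_{m-1})/\partial(\mu_0,\dots,\mu_{m-1})$ is triangular with positive diagonal. Hence the local degree is $(-1)^m o(c)\kappa_0\cdots\kappa_{m-1}$ times the sign of the representation.

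Conversely, a representation of $D$ gives a common zero in the chamber $c$ if every tied pair of $D$ is one of the pairs $(a',b')$ of $c$. If some tied pair is not, the inner sum in \eqref{coef} vanishes. Thus \eqref{cell} is exactly the number of representations, counted with their signs and with the coefficients \eqref{coef}. Theorem \ref{main} is proved. \qed

\subsection{Proof of Corollary \ref{bcss}}

Write $K\sim_NK'$ if no invariant of order $\le N-1$, with values in any abelian group, distinguishes the knots $K$ and $K'$. We use four known results.

(a) An invariant has order $\le p$ in the sense of the resolution if and only if its alternating sum over the resolutions of any immersion with $p+1$ double points vanishes \cite[\S0.2]{V90}, \cite{BL}, \cite[\S2.3]{V01}.

(b) The relation $\sim_N$ is the Goussarov--Habiro $N$-equivalence, and its classes form a group \cite{Ha}.

(c) The map $\pi_0ev_N$ is additive and constant on these classes \cite{BCKS}, and it is surjective \cite{Ko}.

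(d) For any knot $K$, every component of $T_{N+1}$ lying over the component of $ev_N(K)$ contains $ev_{N+1}(K')$ for some $K'\sim_NK$. This follows from the main theorem of Kosanovi\'c \cite{Ko}, applied with base knot $K$: all components of the fibre of $T_{N+1}\to T_N$ are realized by grope cobordisms of degree $N$.

By (c), it remains to show that knots with the same image in $\pi_0T_N$ are $\sim_N$-equivalent. This is trivial for $N=1$, so let $p=N-1\ge1$.

The punctured knots model of $T_{2p}$ is the homotopy limit of the diagram $E_S$ from the proof of Proposition \ref{local}. (Restricting maps to $\R\sm J_S$ is an equivalence, with convex fibres.) A point of this homotopy limit is a compatible family of maps $\Delta^{|S|-1}\to E_S$. It therefore gives a $0$-cycle in $\Tot^\square E_\bullet$, and a path gives a homology between such cycles. By (a) and Step 1 of that proof, every invariant of order $\le p$ extends to a cocycle on $\Tot^\square E_\bullet$. Hence {\em every invariant of order $\le p$ factors through $\pi_0T_{2p}$.}

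Suppose that $K$ and $K'$ have the same image in $\pi_0T_N$. Starting from $K_N=K'$ and applying (d) repeatedly, we obtain knots $K_{i+1}\sim_iK_i$, for $N\le i<2p$, such that $K_i$ and $K$ have the same image in $\pi_0T_i$ for $N\le i\le 2p$. Then $K_{2p}\sim_NK'$ by construction, and $K_{2p}\sim_NK$ by the previous paragraph. So $K\sim_NK'$. Together with (b) and (c), this shows that $\pi_0ev_N$ induces an isomorphism from the Goussarov--Habiro group onto $\pi_0T_N$. \qed

\subsection{Problems}

{\bf 1. One projection.} Does every finite-type class have a formula built from arrows for a single vertical direction, as in Theorem \ref{tt}? For invariants of knots in $\R^3$ this is the theorem of \cite{GPV}. Our argument does not give it in general, because it needs the general position of the $\ell_j$.

{\bf 2. Other formulas.} Proposition \ref{converse} bounds the order of formulas whose boundary cancels locally, as in Lemma \ref{closed}. It does not cover formulas that are closed only because of global identities for planar diagrams, such as those of \cite{Zh}. Does the same bound hold for them?

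\end{document}
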